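\documentclass[12pt,leqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\soc}{soc}
\def\pr{{\rm pr}}
\def\ov{\overline}
\def\cV{{\mathcal V}}
\def\cA{{\mathcal A}}
\def\cT{{\mathcal T}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{example}[theorem]{Example}
\newtheorem{question}[theorem]{Question}

\begin{document}
\title[Wang's theorem without local hypotheses]{Lattices in products of trees and Wang's theorem without local hypotheses}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\setcounter{section}{-1}
\section{Introduction}

A lattice in a connected semisimple Lie group without compact factors has finitely many discrete overgroups. This theorem of H.C. Wang \cite{Wa} has no analogue for the automorphism group of a regular tree $\cT_d$, in which Bass and Kulkarni \cite{BaKu} found infinite ascending chains of co-compact lattices.

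\medskip
For products of two trees, the first positive results relied on the local permutation groups. Glasner \cite{Gl} treated irreducible lattices whose quotient is a single square, for trees of prime degrees. Burger and Mozes \cite{BuMo3} proved that a co-compact lattice $\Gamma<\Aut T_1\times\Aut T_2$ has finitely many discrete overgroups in $G_1\times G_2$, where $G_i=\ov{\pr_i(\Gamma)}$, provided that both $G_i$ are non-discrete and locally quasi-primitive of constant, almost simple type.

\medskip
The most general results we know of are due to Caprace and Le Boudec \cite{CaLB}. They call a non-compact group \emph{quasi just-non-compact} if each of its closed normal subgroups is discrete or co-compact. The groups $G_i$ above have this property by \cite[Prop.~1.2.1]{BuMo1}. They prove Wang's theorem for lattices with dense projections in finite products of non-discrete, compactly generated, totally disconnected groups of this kind, when the lattice is co-compact or the factors have property (T). They also show that a product of regular trees carries finitely many conjugacy classes of vertex-transitive lattices that are locally $2$-transitive on each factor. Irreducibility alone is not enough: Caprace and Vast \cite{CaVa} recently constructed infinite ascending chains of irreducible co-compact lattices in products of trees.

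\medskip
The projections of the lattices of Caprace and Vast to the tree factors have non-trivial kernels. Our main result shows that this is the only way in which finiteness can fail for a co-compact lattice.

\begin{theorem}\label{thmA}
Let $T_1,\dots,T_n$, $n\ge2$, be regular trees of finite degrees at least $3$, and let $G=\Aut T_1\times\dots\times\Aut T_n$.
\begin{itemize}
\item[(1)] A co-compact lattice in $G$ whose projections to the factors are injective has only finitely many discrete overgroups in $G$.
\item[(2)] The lattices in $G$ with injective projections and at most $r$ orbits of vertices have vertex stabilizers of order bounded by a computable function of $r$ and the degrees. They form finitely many conjugacy classes in $G$.
\end{itemize}
\end{theorem}

Nothing is assumed about the local actions, which may be intransitive, or about the normal subgroups of the groups $\ov{\pr_i(\Gamma)}$. The overgroups are taken in the full group $G$. The hypothesis holds for every just infinite co-compact lattice, in particular for the simple groups of \cite{BuMo2}. For $n=2$ it also holds for every residually finite irreducible co-compact lattice (see \cite[\S7]{CKRW}).

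\medskip
Our second theorem allows kernels and non-uniform lattices. A locally compact group is \emph{locally elliptic} if every compact subset lies in a compact subgroup. The \emph{locally elliptic radical} of a locally compact group is its largest closed normal subgroup with this property (see \cite[\S4.D]{CoHa}).

\begin{theorem}\label{thmB}
Let $G_1,G_2$ be compactly generated, totally disconnected, locally compact groups, and let $\Gamma<G_1\times G_2$ be a lattice with dense projections. Then $\Gamma$ has only finitely many discrete overgroups in $G_1\times G_2$ in each of the following cases:
\begin{itemize}
\item[(1)] $\Gamma$ is co-compact, and the locally elliptic radical of $G_i/(\Gamma\cap G_i)$ is discrete for $i=1,2$;
\item[(2)] $G_1$ and $G_2$ are non-discrete and quasi just-non-compact.
\end{itemize}
\end{theorem}

Each case contains the theorem of Burger and Mozes. For two factors, case (2) is \cite[Theorem~A]{CaLB} with neither co-compactness nor property (T). We have not been able to settle the following remaining case.

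\begin{question}\label{que}
Does Theorem \ref{thmA}(1) hold for finitely generated non-uniform lattices with injective projections?
\end{question}

\begin{example}\label{exa}\rm
Without finite generation the answer is negative. In Section \ref{sec:chain} we construct an infinite strictly ascending chain of non-uniform lattices with injective projections in $\Aut\cT_3\times\Aut\cT_3$. Together with \cite{CaVa}, this shows that neither hypothesis of Theorem \ref{thmA}(1) can be omitted.
\end{example}

The main step, Theorem \ref{thm:law}, is that vertex stabilizers which act faithfully on both factors have bounded exponent. Several ideas are borrowed. Passing to the boundary of a fixed point set, and deducing finiteness from uniform discreteness, come from \cite{BuMo3}. The use of Chabauty limits of overgroups follows \cite{CaLB} and \cite{GeLe}. Lemma \ref{lem:solv} uses subnormal subgroups in the manner of the Thompson--Wielandt theorem, and Lemma \ref{lem:rec} uses the classical submodularity argument for minimal cuts.

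\section{A general bound on the exponent}\label{sec:exp}

Graphs are connected, locally finite and simplicial, and are identified with their vertex sets. We write $B(x,k)$ for the ball of radius $k$ about $x$, and $H(x)$ for the stabilizer of $x$ in a group $H$. In this section and the next, $d\ge3$ and $r\ge1$ are fixed, and $X,Y$ are graphs with degrees at most $d$.

For a group $P$, let $v(P)$ be the subgroup generated by the values in $P$ of all laws of $\Sym(d)$. The operator $v$ is monotone, commutes with epimorphisms and with finite direct products, and is trivial on subgroups of powers of $\Sym(d)$. Let $\cV_\nu$ be the class of groups $P$ with $v^\nu(P)=\{e\}$. This class is defined by laws, and its members have exponent dividing $(d!)^\nu$. They are locally finite, because the variety generated by a finite group is locally finite \cite[15.71]{Ne}.

\begin{theorem}\label{thm:law}
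There is a computable $\nu=\nu(d,r)$ with the following property. Let $\Lambda<\Aut X\times\Aut Y$ be discrete, with at most $r$ orbits on $X\times Y$. If the stabilizer of every $(x,y)\in X\times Y$ acts faithfully on $X$ and faithfully on $Y$, then these stabilizers belong to $\cV_\nu$.
\end{theorem}

We begin with a lemma on a single graph. Its bound does not depend on the length of the series.

\begin{lemma}\label{lem:series}
Let $H<\Aut Y$ have finite vertex stabilizers and at most $r$ orbits. Let $H^0\supset H^1\supset\dots\supset H^m$ be normal subgroups of $H$ such that, for every $y$, the group $H^m(y)$ is trivial and all $H^i(y)/H^{i+1}(y)$ are abelian. Then $H^0(y)\in\cV_{2rd^2}$ for every $y$.
\end{lemma}

\begin{proof}
A \emph{family} is a collection $A=(A_y)_{y\in Y}$ of subgroups $A_y<H(y)$ with $hA_yh^{-1}=A_{hy}$ for all $h\in H$. There are finitely many families. Since $A_y$ is normal in $H(y)$, a product of families is a family. In this proof $y,z$ always denote adjacent vertices, and $A_{yz}=A_y\cap A_z$. Call $A$ \emph{saturated} if $A_y\cap H(z)=A_{yz}$ for all $y,z$. Put
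\[
\rho(A)=\sum_{(y,z)}|A_y\cdot z|,
\]
where the sum is over representatives of the at most $rd$ orbits of oriented edges. The function $\rho$ is monotone and at most $rd^2$.

Let $D$ be saturated. Call a family $C\supset D$ \emph{flat over $D$} if $C_y=D_yC_{yz}$ for all $y,z$. A product of such families is flat over $D$, so there is a largest one, denoted $\widehat D$. A family which is flat over the trivial family is constant, so it fixes $Y$ pointwise and is trivial. If $D\subset N$ are saturated, then $N\widehat D$ is flat over $N$, whence $\widehat D\subset\widehat N$.

The families $(H^i(y))_y$ are saturated. Refine them to a maximal chain of saturated families from the trivial family to $(H^0(y))_y$. Let $D\subsetneq N$ be consecutive terms. We prove:
\begin{itemize}
\item[(a)] if $\rho(D)=\rho(N)$, then $\widehat N=\widehat D$;
\item[(b)] if $\rho(D)<\rho(N)$, then $v^2(\widehat N_y)\subset\widehat D_y$ for all $y$.
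\end{itemize}
Case (b) occurs at most $rd^2$ times along the chain, so the lemma follows.

In case (a) we have $N_y\cdot z=D_y\cdot z$, that is, $N_y=D_yN_{yz}$. Then $\widehat N_y=N_y\widehat N_{yz}=D_y\widehat N_{yz}$, so $\widehat N$ is flat over $D$.

In case (b) put $K=\widehat N$. The abelian group $M_y=N_y/D_y$ is a $K_y$-module on which $N_y$ acts trivially. As $K_y=N_yK_{yz}$, its $K_y$-submodules are exactly its $K_{yz}$-submodules. As $D$ is saturated, the $K_{yz}$-module $M_{yz}=N_{yz}/D_{yz}$ embeds in both $M_y$ and $M_z$. For $t\in\{d,\infty\}$, let $\soc_t$ denote the sum of the simple submodules of order at most $t$. Then
\[
\soc_t(M_y)\cap M_{yz}=\soc_t(M_{yz})=\soc_t(M_z)\cap M_{yz}.
\]
Since $N$ is saturated, it follows that the preimages of the $\soc_t(M_y)$ in the $N_y$ form a saturated family. By maximality of the chain, this family is $D$ or $N$.

Taking $t=\infty$ shows that every $M_y$ is semisimple. Since $\rho(D)<\rho(N)$, there is an edge with $N_y\ne D_yN_{yz}$, and for this edge $1<[M_y:M_{yz}]\le d$. A complement of $M_{yz}$ shows that $\soc_d(M_y)\neq0$. Taking $t=d$, we conclude that every $M_y$ is a direct sum of simple modules of order at most $d$. Hence $v(M_y)$ is trivial, and $v(K_y)$ acts trivially on $M_y$.

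Now take any edge $(y,z)$, and let $P$ be the image of $K_{yz}$ in $K_y/D_y=M_yP$. We have $v(M_yP)\subset M_y\,v(P)$, and the latter group is a quotient of $M_y\times v(P)$. Thus $v^2(M_yP)=v^2(P)$, that is,
\[
D_y\,v^2(K_y)=D_y\,v^2(K_{yz}).
\]
So the family $(D_y\,v^2(K_y))_y$ is flat over $D$, which proves (b).
\end{proof}

\noindent
{\bf Notation:} Let $\Lambda$ be as in Theorem \ref{thm:law}. For $x\in X$, let $\Lambda_k(x)$ be the subgroup of $\Lambda$ fixing $B(x,k)$ pointwise. Let $F_k(x,y)$ be the stabilizer of $y\in Y$ in $\Lambda_k(x)$, and put
\[
W_k(x)=\langle F_k(x,y):y\in Y\rangle<\Lambda_k(x).
\]
The group $\Lambda(x)=\Lambda_0(x)$ acts faithfully on $Y$, with finite stabilizers and at most $r$ orbits. Both $\Lambda_k(x)$ and $W_k(x)$ are normal in $\Lambda(x)$.

\begin{lemma}\label{lem:plateau}
Let $a\ge0$ and $j\ge1$. There is $c$ with $a\le c\le a+rd^2j$ such that, for all $k\ge c$ and $x\in X$, the permutation group induced by $W_k(x)$ on $B(x,k+j)$ embeds in a finite direct product of quotients of groups $F_c(x',y)$.
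\end{lemma}

\begin{proof}
Sum the numbers $|F_k(x,y)\cdot z|$ over representatives of the $\Lambda$-orbits of triples $(x,y,z)$ with $y,z\in Y$ adjacent. The sum is a non-increasing function of $k$ with values in $\{0,\dots,rd^2\}$. It therefore takes the same value at $c$ and at $c+j$ for some $c$ in the stated range. For all such triples we then have
\[
F_c(x,y)=F_{c+j}(x,y)\,\big(F_c(x,y)\cap F_c(x,z)\big).
\]
As $Y$ is connected, the group induced by $F_c(x,y)$ on $B(x,c+j)$ does not depend on $y$. It is therefore also the group induced by $W_c(x)$. For $k\ge c$, the ball $B(x,k+j)$ is the union of the balls $B(x',c+j)$ with $x'\in B(x,k-c)$, and $W_k(x)<W_c(x')$ for each such $x'$. Restriction to these balls gives the embedding.
\end{proof}

\begin{lemma}\label{lem:solv}
There is $a\le1+r\log_2\big((d^2+1)!\big)$ such that all the groups $F_a(x,y)$ are solvable.
\end{lemma}

\begin{proof}
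The group induced by $F_k(x,y)$ on $B(y,2)$ decreases with $k$ and has order at most $(d^2+1)!$. There are at most $r$ orbits of pairs $(x,y)$. So there is $a\ge1$, within the stated bound, such that $F_a(x,y)$ and $F_{a+1}(x,y)$ induce the same group on $B(y,2)$ for all $(x,y)$.

Suppose that some $F_a(x,y)$ is not solvable, and let $A$ be a minimal non-solvable subnormal subgroup of it. Then $A$ is perfect, its proper normal subgroups are solvable, and it is subnormal in $F_0(x,y)$.

If $A$ fixes $B(y,2)$ pointwise and $z$ is adjacent to $y$, then $A$ is subnormal in $F_0(x,z)$. Indeed, the kernel of $F_0(x,z)$ on $B(z,1)$ lies between $A$ and $F_0(x,y)$. Since $A$ acts non-trivially on $Y$, we can thus move $y$ along a path until $A$ acts non-trivially on $B(y,2)$. In the same way, as long as $A$ fixes $B(x,a+1)$ pointwise, we can replace $x$ by any neighbor. Since $A$ acts non-trivially on $X$, we arrive at a pair $(x,y)$ with the following property: $A$ is subnormal in $F_a(x,y)$, but is contained neither in $Q=F_{a+1}(x,y)$ nor in the kernel $P$ of $F_a(x,y)$ on $B(y,2)$.

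By the choice of $a$ we have $F_a(x,y)=PQ$. Modulo $P\cap Q$ this is a direct product $\ov P\times\ov Q$. The projection $A_1$ of $\ov A$ to $\ov P$ is perfect, so $[A_1,\ov A]=[A_1,A_1]=A_1$. Hence $A_1=[A_1,\ov A,\dots,\ov A]$ for any number of terms, and subnormality gives $A_1\subset\ov A$. Thus $A_1$ lies in $\ov A\cap\ov P=\ov{A\cap P}$, which is solvable. So $A_1$ is trivial and $A\subset Q$, a contradiction.
\end{proof}

\noindent
{\bf Proof of Theorem \ref{thm:law}.}
Take $a$ from Lemma \ref{lem:solv}, and then $c$ from Lemma \ref{lem:plateau} with $j=1$. Fix $x$. For $k\ge c$ the quotient of $W_k(x)$ by $W_k(x)\cap\Lambda_{k+1}(x)$ is solvable. Using the derived series of these quotients, refine the chain
\[
W_c(x)\supset W_c(x)\cap\Lambda_{c+1}(x)\supset W_{c+1}(x)\supset W_{c+1}(x)\cap\Lambda_{c+2}(x)\supset\cdots
\]
of normal subgroups of $\Lambda(x)$. The groups $W_k(x)\cap\Lambda_{k+1}(x)$ and $W_{k+1}(x)$ have the same vertex stabilizers $F_{k+1}(x,y)$ in $Y$, and these are all trivial for large $k$. So Lemma \ref{lem:series} applies, and $F_c(x,y)\in\cV_{2rd^2}$. Each $F_k(x,y)/F_{k+1}(x,y)$ embeds in a power of $\Sym(d)$. Therefore $F_0(x,y)\in\cV_{c+2rd^2}$, where $c\le a+rd^2$.
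\qed

\section{Products of trees}

When one of the graphs is a tree and the whole group acts faithfully on each factor, the bound on the exponent improves to a bound on the order.

\begin{theorem}\label{thm:bound}
There is a computable $c_0=c_0(d,r)$ with the following property. Let $Y$ be a regular tree of degree at least $3$, and let $\Lambda<\Aut X\times\Aut Y$ be discrete, with at most $r$ orbits on $X\times Y$ and with injective projections. Then $F_{c_0}(x,y)$ is trivial for all $(x,y)$.
\end{theorem}

\begin{lemma}\label{lem:hyp}
In this situation, if $W_m(x)$ is non-trivial, then it contains an element $w$ of infinite order with $\dist(y,wy)\le2rd$ for some $y\in Y$.
\end{lemma}

\begin{proof}
The group $W=W_m(x)$ is generated by elements fixing a vertex of $Y$. Suppose that their fixed subtrees meet pairwise. By Helly's property, any finitely many of these elements lie in a vertex stabilizer of $\Lambda(x)$. These stabilizers have bounded order, so $W$ is finite and fixes a vertex. Its fixed subtree is invariant under the co-compact group $\Lambda(x)$, hence equals $Y$. This contradicts faithfulness.

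So two of the fixed subtrees are disjoint. Thus there are $g,h\in W$ and a geodesic $y_0,\dots,y_s$, $s\ge1$, such that $g$ fixes $y_0$ but not $y_1$, and $h$ fixes $y_s$ but not $y_{s-1}$. Choose these data with $s$ minimal. If some $\lambda\in\Lambda(x)$ maps $(y_j,y_{j+1})$ to $(y_i,y_{i+1})$ with $i<j$, then $g$, $\lambda h\lambda^{-1}$ and the geodesic $y_0,\dots,y_i,\lambda y_{j+1},\dots,\lambda y_s$ contradict minimality. Hence $s\le rd$. The fixed subtrees of $g$ and $h$ are disjoint, so $w=hg$ is hyperbolic \cite[I.6.5]{Se}. Finally, $\dist(y_0,wy_0)=\dist(y_0,hy_0)\le2s$.
\end{proof}

\noindent
{\bf Proof of Theorem \ref{thm:bound}.}
With $\nu$ from Theorem \ref{thm:law}, put
\[
q=(d!)^\nu,\qquad \ell=2rdq,\qquad j=rd^{\ell+1}+1,\qquad c_0=rd^2j.
\]
Let $c\le c_0$ be given by Lemma \ref{lem:plateau} for this $j$ and $a=0$. Suppose that the theorem fails. Then there is a largest $m$ for which some $F_m(x_0,y)$ is non-trivial, and $m\ge c$.

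Lemma \ref{lem:hyp} gives $w\in W_m(x_0)$ of infinite order and $y_0\in Y$ with $\dist(y_0,w^qy_0)\le\ell$. By Lemma \ref{lem:plateau} and Theorem \ref{thm:law}, the group induced by $W_m(x_0)$ on $B(x_0,m+j)$ has exponent dividing $q$. Setting
\[
S_k(x,y)=\{\lambda\in\Lambda_k(x):\dist(y,\lambda y)\le\ell\},
\]
we obtain $e\ne w^q\in S_{m+j}(x_0,y_0)$.

For $k>m$ the group $\Lambda_k(x)$ acts freely on the vertices of $Y$, so $1\le|S_k(x,y)|\le d^{\ell+1}$. The sets $S_k(x,y)$ decrease with $k$. Summing their sizes over the at most $r$ orbits of pairs, we find $k$ with $m<k<m+j$ such that $S_k(x,y)=S_{k+1}(x,y)$ for all $(x,y)$. If $x'$ is adjacent to $x$, then
\[
S_k(x,y)=S_{k+1}(x,y)\subset S_k(x',y).
\]
So $S_k(x,y)$ is independent of $x$, and its elements fix $X$ pointwise. As $w^q\in S_k(x_0,y_0)$, this contradicts the injectivity of the projection to $\Aut X$.
\qed

\medskip\noindent
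{\bf Proof of Theorem \ref{thmA}.}
Apply Theorem \ref{thm:bound} to the $1$-skeleton $X$ of $T_1\times\dots\times T_{n-1}$ and to $Y=T_n$. The lattices in (2) then meet a fixed identity neighborhood of $G$ trivially, and the stabilizer of $(x,y)$ in any of them embeds in $\Sym(B(x,c_0))$.

Label each cell of the cube complex $T_1\times\dots\times T_n$ by its set of directions, and pass to the barycentric subdivision. This complex is simply connected. An action on it is therefore determined, up to label-preserving equivariant isomorphism, by its labelled quotient complex of groups \cite[III.$\mathcal C$.3]{BrHa}. Such an isomorphism is an element of $G$. For the lattices in (2), the number of cells of the quotient and the orders of the local groups are bounded. This leaves finitely many complexes of groups and proves (2).

Let $\Gamma$ be as in (1), with $r$ orbits of vertices, and let $\Lambda>\Gamma$ be discrete. As $[\Lambda:\Gamma]<\infty$, the kernel of each projection of $\Lambda$ is finite. Its fixed point set in each $T_i$ is non-empty, convex and $\Lambda$-invariant, hence is all of $T_i$. So $\Lambda$ is one of the lattices in (2), and all such $\Lambda$ meet a fixed identity neighborhood trivially.

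We conclude with \cite[Prop.~1.1]{BuMo3}: if a lattice is finitely generated and its finite index subgroups have discrete centralizers, then only finitely many of its overgroups meet a given identity neighborhood trivially. Here $\Gamma$ is finitely generated because it is co-compact. The centralizers are trivial, because an automorphism of $T_i$ commuting with a co-compact group has bounded displacement.
\qed

\section{Lattices with dense projections}

Until the proof of Theorem \ref{thmB}, let $G_1<\Aut X$ and $G_2<\Aut Y$ be closed vertex-transitive groups of graph automorphisms, and let $\Gamma<G=G_1\times G_2$ be a lattice with dense projections. Then $\Gamma$ is transitive on $X$ and on $Y$. Fix $x_0\in X$ and $y_0\in Y$.

The closed subgroups of $G$ form a compact metrizable space in the Chabauty topology. Convergence $\Lambda_n\to L$ means that every element of $L$ is the limit of a sequence $\lambda_n\in\Lambda_n$, and that every cluster point of any sequence $\lambda_n\in\Lambda_n$ lies in $L$.

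\begin{proposition}\label{prop:isol}
Let $\Lambda_n$ be discrete subgroups of $G$ containing $\Gamma$ and converging to $L$. If $L\cap G_1$ and $L\cap G_2$ are discrete, then $\Lambda_n=L$ for all large $n$.
\end{proposition}

The following lemma takes the place of a finite fundamental domain.

\begin{lemma}\label{lem:rec}
There are a finite set $C\subset Y$ and a finitely generated subgroup $\Delta<\Gamma(x_0)$ with the following property: for every $x\in X$ there is $y\in\Delta C$ with $(x,y)\in\Gamma\cdot(\{x_0\}\times C)$.
\end{lemma}

\begin{proof}
For a subgroup $\Theta$ of some $\Gamma(x)$ and a $\Theta$-invariant function $f\ge0$ on $Y$, put
\[
\|f\|_\Theta=\sum_{y\in\Theta\backslash Y}\frac{f(y)}{|\Theta(y)|},\qquad
\nabla f(y)=\sum_{\dist(y,z)=1}|f(y)-f(z)|.
\]
Since $\Gamma$ is a lattice, $\|1\|_{\Gamma(x)}<\infty$. If $\Theta'<\Theta$ and $f$ is $\Theta'$-invariant, counting double cosets gives
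\begin{equation}\label{eq:unfold}
\Big\|\sum_{\theta\in\Theta'\backslash\Theta}f\circ\theta\Big\|_\Theta=\|f\|_{\Theta'}.
\end{equation}
In particular, passing to a subgroup of finite index multiplies all norms by the index. For a set $A\subset Y$ invariant under a finite index subgroup $\Theta$ of $\Gamma(x_0)$, the numbers
\[
\mu(A)=\|1_A\|_\Theta/\|1\|_\Theta,\qquad \beta(A)=\|\nabla1_A\|_\Theta/\|1\|_\Theta
\]
are thus independent of $\Theta$. They are $\Gamma$-invariant, since $\Gamma$ commensurates $\Gamma(x_0)$.

Let $\Gamma_1(x_0)$ be the pointwise stabilizer of $B(x_0,1)$ in $\Gamma$, and let $\cA$ be the set of $\Gamma_1(x_0)$-invariant subsets $A\subset Y$ with $\mu(A)\le1/2$. It is compact for pointwise convergence, and $\mu,\beta$ are continuous on it. As $Y$ is connected, there is $\varepsilon>0$ such that $\beta(A)\ge\varepsilon$ for all $A\in\cA$ with $\mu(A)\ge1/4$.

\medskip\noindent
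{\bf Claim:} $\beta(A)\ge\varepsilon\mu(A)$ for all $A\in\cA$.

\medskip
Consider the minimizers of $\Phi=\beta-\varepsilon\mu$ on $\cA$. They satisfy $\Phi\le\Phi(\emptyset)=0$, hence $\mu<1/4$. The union of two minimizers $A,A'$ therefore lies in $\cA$. It is again a minimizer, because
\[
\Phi(A\cup A')+\Phi(A\cap A')\le\Phi(A)+\Phi(A').
\]
By compactness there is a largest minimizer $A$. It is $\Gamma(x_0)$-invariant, since $\Gamma(x_0)$ preserves $\cA$ and $\Phi$. If $\gamma\in\Gamma$ and $\dist(x_0,\gamma x_0)\le1$, then $\gamma A$ is invariant under $\Gamma(\gamma x_0)\supset\Gamma_1(x_0)$. So $\gamma A$ is a minimizer, and $\gamma A\subset A$. These $\gamma$ form a symmetric generating set of $\Gamma$, which is transitive on $Y$. Hence $A=\emptyset$, and the claim follows.

\medskip
Choose a finite $C\subset Y$ so large that $A_0=\Gamma(x_0)C$ satisfies $\mu(A_0)\ge1/2$ and $\beta(A_0)<\varepsilon/2$. Let $\Omega_x$ be the set of $y$ with $(x,y)\in\Gamma\cdot(\{x_0\}\times C)$; thus $\Omega_{\gamma x_0}=\gamma A_0$. Applying the claim to level sets and translating by $\Gamma$, we get
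\begin{equation}\label{eq:cheeger}
\|\nabla f\|_{\Gamma(x)}\ge\varepsilon\|f\|_{\Gamma(x)}
\end{equation}
for every $\Gamma(x)$-invariant $f\ge0$ vanishing on $\Omega_x$.

Let $C'$ be the $2$-neighborhood of $C$. Let $\Delta$ be generated by the finitely many $\theta\in\Gamma(x_0)$ with $\theta C'\cap C'\ne\emptyset$, and put $E=\Delta C$. The groups $\Delta$ and $\Gamma(x_0)$ have the same stabilizers and the same orbit relation on $C'$, and $E\cap C'=A_0\cap C'$. Hence
\[
\|\nabla1_E\|_\Delta=\|\nabla1_{A_0}\|_{\Gamma(x_0)}<\varepsilon\|1_{A_0}\|_{\Gamma(x_0)}=\varepsilon\|1_E\|_\Delta<\infty.
\]
Given $x\in X$, the group $\Delta(x)$ has finite index in $\Delta$, so $\|\nabla1_E\|_{\Delta(x)}<\varepsilon\|1_E\|_{\Delta(x)}<\infty$. By \eqref{eq:unfold} and the triangle inequality, the function $f=\sum_{\theta\in\Delta(x)\backslash\Gamma(x)}1_E\circ\theta$ is finite and violates \eqref{eq:cheeger}. It therefore does not vanish on $\Omega_x$, which means that $E$ meets $\Omega_x$.
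\end{proof}

\noindent
{\bf Proof of Proposition \ref{prop:isol}.}
Let $U_k<G_1$ and $V_k<G_2$ be the pointwise stabilizers of $B(x_0,k)$ and $B(y_0,k)$. Choose $a$ such that $L\cap U_a$ and $L\cap V_a$ are trivial.

\medskip\noindent
{\bf Claim:} Let $\Sigma_n\subset G$ be sets invariant under conjugation by $\Gamma$, such that every cluster point of every sequence $\sigma_n\in\Sigma_n$ lies in $L$. Then there is an identity neighborhood $W$ with $\Sigma_n\cap W\subset\{e\}$ for all large $n$.

\medskip
Otherwise, after passing to a subsequence, there are non-trivial $\sigma_n\in\Sigma_n$ tending to $e$. By symmetry we may assume that $\pr_1(\sigma_n)\ne e$ for all $n$. Take $C$ and $\Delta$ from Lemma \ref{lem:rec}, a finite symmetric generating set $S$ of $\Delta$, and $t$ with $C\cup Sy_0\subset B(y_0,t)$.

Let $R\ge a+2t$. Since $L\cap V_a$ is trivial, compactness gives $k$ such that
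\[
\Sigma_n\cap(U_k\times V_a)=\Sigma_n\cap(U_k\times V_R)\qquad\text{for all }n\ge k.
\]
Each $s\in S$ conjugates $U_k\times V_R$ into $U_k\times V_a$. So the displayed set is invariant under conjugation by $\Delta$ (compare \cite[Prop.~2.5]{CaMo}). For large $n$ it contains $\sigma_n$, and then $\sigma_n$ fixes $B(y,R-t)$ pointwise for every $y\in\Delta C$.

For large $n$ we also have $e\neq\pr_1(\sigma_n)\in U_a$. So there is $x\in X$ such that $\sigma_n$ is trivial on $B(x,a)$ but not on $B(x,a+1)$. Lemma \ref{lem:rec} provides $y\in\Delta C$ and $\gamma\in\Gamma$ with $\gamma x=x_0$ and $\gamma y\in C$. Then
\[
\gamma\sigma_n\gamma^{-1}\in\Sigma_n\cap\big((U_a\setminus U_{a+1})\times V_{R-2t}\big).
\]
Letting $R$ and $n$ tend to infinity, we obtain a non-trivial element of $L\cap U_a$. This contradiction proves the claim.

\medskip
The claim with $\Sigma_n=L$ shows that $L$ is discrete. So $L$ is a finite union of cosets $\Gamma l_i$, and the claim applies to $\Sigma_n=\Lambda_nL=\bigcup_i\Lambda_nl_i$. It follows that if $\lambda_n\in\Lambda_n$ tends to $l\in L$ along a subsequence, then $\lambda_n=l$ eventually along that subsequence. In particular $L<\Lambda_n$ for large $n$.

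Choose a compact set $Z\subset G$ whose image in $L\backslash G$ has more than half of the total volume. If $\Lambda_n\supsetneq L$, this image does not inject into $\Lambda_n\backslash G$, so $\Lambda_n\setminus L$ meets $ZZ^{-1}$. If this happened infinitely often, elements of $\Lambda_n\setminus L$ would converge along a subsequence, contrary to the previous paragraph.
\qed

\medskip\noindent
{\bf Proof of Theorem \ref{thmB}.}
If $P_i<G_i$ is a compact open subgroup, then $G_i/P_i$ is the vertex set of a $G_i$-invariant connected locally finite graph \cite[Prop.~2.E.9]{CoHa}. If $P_i$ has trivial normal core, $G_i$ is a closed subgroup of the automorphism group of this graph. We take these graphs as $X$ and $Y$.

\medskip
(1) The discrete group $\Gamma\cap G_i$ is normalized by $\pr_i(\Gamma)$, so it is normal in $G_i$. Dividing by these two subgroups, we may assume that $\Gamma$ has injective projections and that the locally elliptic radical $R_i$ of $G_i$ is discrete. Choose $P_i$ with $P_i\cap R_i=\{e\}$. Its core is compact and normal, hence trivial.

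Suppose that $\Gamma$ has pairwise distinct discrete overgroups $\Lambda_n$. We may assume that $\Lambda_n\to L$. By Proposition \ref{prop:isol} and symmetry, we may assume that $N=L\cap G_2$ is non-discrete. It is closed and normal in $G_2$.

The group $\Lambda_n\cap G_i$ is finite and normal in $G_i$. It thus lies in $R_i$ and acts freely on $G_i/P_i$. Hence Theorem \ref{thm:law} applies to every $\Lambda_n$, with $r$ the number of orbits of $\Gamma$. So $\Lambda_n\cap(P_1\times P_2)\in\cV_\nu$ with $\nu$ independent of $n$. Laws pass to the limit, and therefore $J=L\cap(P_1\times P_2)$ belongs to $\cV_\nu$.

Consider the open subgroup $O=JN$ of $L$. The group $\Gamma\cap O$ embeds in $\pr_1(O)=\pr_1(J)$, so it is locally finite. If $O'$ is a compactly generated open subgroup of $O$, then $\Gamma\cap O'$ is a co-compact lattice in $O'$. It is finitely generated, hence finite, and so $O'$ is compact. Thus $O$ and $N$ are locally elliptic. This gives $N<R_2$, a contradiction.

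\medskip
(2) We first check that the condition on the radicals in (1) holds. Let $K=\Gamma\cap G_i$, and let $R/K$ be the locally elliptic radical of $G_i/K$. Suppose that $R$ is non-discrete. Then it is co-compact, hence compactly generated, so $R/K$ is compact. Thus the discrete normal subgroup $K$ is co-compact and finitely generated. It is therefore centralized by a compact open subgroup of $G_i$, which then has finitely many conjugates. Their intersection is a compact open normal subgroup. It is neither discrete nor co-compact, a contradiction.

It remains to treat non-uniform $\Gamma$. Compact normal subgroups of $G_i$ are finite, so a small enough $P_i$ has trivial core. Suppose again that there are pairwise distinct discrete overgroups $\Lambda_n\to L$. By Proposition \ref{prop:isol} we may assume that the normal subgroup $L\cap G_2$ of $G_2$ is non-discrete, hence co-compact. As $\Gamma$ is transitive on $X$, there is a finite set $D$ with $LD=X\times Y$. For large $n$, each of the finitely many neighbors of $D$ lies in $\Lambda_nD$, so $\Lambda_nD=X\times Y$ by connectedness. Then $\Lambda_n$ and its finite index subgroup $\Gamma$ are co-compact, a contradiction.
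\qed

\section{An ascending chain of non-uniform lattices}\label{sec:chain}

We now construct Example \ref{exa}. We define increasing sequences of groups $L_n$ and of trees $X_n,Y_n$, with compatible actions of $L_n$ on both trees without inversions. For each tree the quotient will be a loop with a path attached. The \emph{level} of a vertex is the distance from its image to the loop. We maintain the following property:
\begin{itemize}
\item[$(*)$] $L_n$ has finitely generated free normal subgroups $A,B$ such that $L_n/AB$ is a finite $2$-group, $A$ acts freely on $X_n$ and trivially on $Y_n$, and $B$ acts freely on $Y_n$ and trivially on $X_n$.
\end{itemize}
Start with $L_0=\mathbb Z\times\mathbb Z$ acting on two lines. Enumerate each $L_i$ when it is constructed, and let $E_n$ consist of the first $n$ non-trivial elements of each of $L_0,\dots,L_n$.

Let $n$ be even; for odd $n$, exchange the roles of the two trees. Put $L'=L_n\times\mathbb Z/2$, the new factor acting trivially on both trees. Free groups are residually finite $2$-groups. After replacing $A$ and $B$ by characteristic subgroups of $2$-power index, we may thus assume that no element of $E_n$ is trivial in $Q=L'/AB$. Since $Q$ is a $2$-group, the module $M=\mathbb F_2[Q]$ has submodules $0=M_0\subset\dots\subset M_s=M$ with $|M_i|=2^i$.

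Let $x\in X_n$ have maximal level, and put $H=L'(x)$. At the image of $x$ in the graph of groups of $L'$ acting on $X_n$, attach a path with vertex groups $M_i\rtimes H$ and edge groups $M_{i-1}\rtimes H$, for $1\le i\le s$. The fundamental group is
\[
L_{n+1}=L'*_H(M\rtimes H).
\]
Let $X_{n+1}\supset X_n$ be the Bass--Serre tree of this graph of groups. Let $L_{n+1}$ act on $Y_{n+1}=Y_n$ through the retraction to $L'$ which kills $M$.

To check $(*)$, note that $A$ and $B$ act trivially on $M$, and that $B<H$. So $B$ is normal in $L_{n+1}$, and it acts trivially on $X_{n+1}$. The preimage $A^+$ of $A$ under the natural map $L_{n+1}\to M\rtimes L'$ is normal and acts trivially on $Y_n$. It meets the vertex groups of $X_{n+1}$ trivially, and $L_{n+1}/A^+B\cong M\rtimes Q$. Thus $A^+$ acts freely and co-compactly on $X_{n+1}$, and $(*)$ holds with $A^+$ and $B$.

The group $L=\bigcup L_n$ acts on $X=\bigcup X_n$ and $Y=\bigcup Y_n$. Both trees are $3$-regular. Indeed, each vertex has one neighbor of higher level, and two further neighbors, which are of lower level or, at level $0$, lie over the loop. An element of $H$ fixing the orbit $Mx$ pointwise acts trivially on $M$, so it is trivial in $Q$. Hence, for even $n$, every element of $E_n$ acts non-trivially on $X_{n+1}$. It follows that $L$ acts faithfully on $X$, and likewise on $Y$.

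Killing $L_0$ and all the modules $M$ defines an epimorphism $\chi:L\to\bigoplus_{\mathbb N}\mathbb Z/2$. Put $\Gamma=\ker\chi$ and $\Gamma_n=\Gamma\cap L_n$. We show by induction that $\Gamma_n$ is transitive on the pairs in $X_n\times Y_n$ of given levels $(a,b)$, with stabilizers of order $2^{a+b}$. This is clear for $n=0$. In the step above, the inductive hypothesis implies that $\chi$ maps every vertex group of $X_{n+1}$ onto $\chi(L_{n+1})$. So $\Gamma_{n+1}$ is transitive on each level of $X_{n+1}$. Its vertex groups are those of $\Gamma_n$ together with the groups $M_i\rtimes\Gamma_n(x)$, and $M_i$ acts trivially on $Y_n$. This gives the assertion for $n+1$.

Thus $\Gamma$ is discrete in $\Aut X\times\Aut Y$, with infinitely many orbits of vertices, and
\[
\sum_{(x,y)\in\Gamma\backslash(X\times Y)}\frac1{|\Gamma(x,y)|}=\sum_{a,b\ge0}2^{-a-b}=4.
\]
So $\Gamma$ is a non-uniform lattice. The groups $\chi^{-1}\big((\mathbb Z/2)^k\big)$, $k\ge0$, contain $\Gamma$ with index $2^k$. They form the required chain of lattices with injective projections.

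\end{document}
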